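\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\H}{\mathbb H}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\Rho}{\mathsf P}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ddb}{\partial\bar\partial}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Divisible domains in quaternionic projective space]{Weyl Structures and Divisible Domains in Quaternionic Projective Space}
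\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $n\geq2$ the balls are the only bounded domains in $\HP^n$ on which a discrete group of projective transformations acts cocompactly. Neither convexity nor regularity of the boundary is assumed. This settles the case of $\HP^n$ in a rigidity problem of van Limbeek and Zimmer. The proof starts from a canonical section of the bundle of Weyl structures, whose Rho tensor gives rise to exact forms of Monge--Amp\`ere type. These forms control the subvarieties and the holomorphic vector bundles of the twistor space of the quotient. We also show that a closed locally flat quaternionic manifold of dimension at least $8$ is quaternionic hyperbolic if and only if it admits a Lagrangian Weyl structure with positive definite Rho tensor.
\end{abstract}

\maketitle

\section{Introduction}\label{1}

A locally flat parabolic geometry is given by charts with values in a flag manifold $G/P$ and transition maps in $G$. A basic source of closed examples is provided by domains $\Omega\subset G/P$ on which a discrete subgroup of $G$ acts properly and cocompactly. If in addition $\Omega$ is bounded in an affine chart, then it is called \emph{divisible}. Many symmetric spaces of non-compact type can be realized in this way. In real projective space and in the conformal sphere there are also non-symmetric divisible domains, which can for instance be obtained by bending \cite{JM}.

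W.~van Limbeek and A.~Zimmer raised the question whether this flexibility occurs in other flag manifolds, and conjectured that it does not, see \cite{vLZ}, Conjecture 2.6 of \cite{Z18}, and Conjecture 1.9 of \cite{Gal26} for a recent formulation. They proved rigidity for convex domains in the Grassmannian of $p$-planes in $\R^{2p}$, and Zimmer \cite{Z18} excluded non-maximal parabolic subgroups of simple groups. Shilov boundaries of tube domains were treated by B.~Galiay \cite{Gal24} and Einstein universes by A.~Chalumeau and Galiay \cite{CG}. For complex projective space, one can use a K\"ahler--Einstein metric on the quotient and the Chern class identities of Kobayashi and Ochiai \cite{KO}. For quaternionic projective space there is no such metric to start from. The best result we know of in this case is due to Zimmer \cite{Z16}, and it requires the boundary to be of class $C^1$. Our main result, which we prove as Theorem \ref{main}, needs no assumption on the boundary.

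\begin{thm*}
For $n\geq2$, every divisible domain in $\HP^n$ is a ball. More generally, a closed locally flat quaternionic manifold of dimension $4n\geq8$, whose developing map has bounded image, is quaternionic hyperbolic.
\end{thm*}

The statement fails for $n=1$, since $\HP^1$ is the conformal $4$-sphere.

Our starting point is the work of A.~\v Cap and T.~Mettler \cite{CM}. They study Weyl structures as submanifolds of a bundle $A\to M$, introduced in \cite{Herzlich}, which carries a natural symplectic form for torsion-free AHS structures. In this picture the Rho tensor is the derivative of a section of $A$, and for Lagrangian sections it is a Hessian. Its determinant leads to invariant Monge--Amp\`ere equations and, in real projective geometry, to a characterization of convexity. We apply this point of view to quaternionic structures. Every hyperplane that misses a bounded domain defines a constant section of $A$, and in Section \ref{2} we average these sections to obtain a canonical Lagrangian Weyl structure. The quaternionic Hermitian part of its Rho tensor is positive definite.

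We do not solve a Monge--Amp\`ere equation. Instead, in Section \ref{3} we use the \emph{mixed} determinants of the Rho tensor. They define differential forms on a compact complex manifold, which are exact and still have positivity properties. Together with the theorem of Li and Yau on Hermitian--Einstein metrics, this leads to the following result, see Theorem \ref{bundles}.

\begin{thm*}
Let $Z$ be the twistor space of a closed locally flat quaternionic manifold of dimension at least $8$ with bounded developing map. If a holomorphic vector bundle on $Z$ has no coherent subsheaves of intermediate rank, then its restriction to each twistor line is a sum of line bundles of equal degree.
\end{thm*}

The tangent bundle of $Z$ does not split in this way, so $Z$ must carry a holomorphic distribution. In Section \ref{4} we use this to construct a polynomial that vanishes on the boundary of the domain. The domain is then invariant under a connected semisimple group, and in Section \ref{5} we show that it is a ball. There we also obtain, as Corollary \ref{rho}, a quaternionic counterpart to the characterization of convexity in \cite{CM}:

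\begin{cor*}
A closed locally flat quaternionic manifold of dimension at least $8$ admits a Lagrangian Weyl structure with positive definite Rho tensor if and only if it is quaternionic hyperbolic.
\end{cor*}

Several ideas are borrowed from other contexts. The averaging imitates the characteristic function of a convex cone due to Koszul and Vinberg \cite{Vinberg}. The linear algebra of Section \ref{3.1} comes from the work of S.~Alesker and M.~Verbitsky on HKT geometry \cite{AV,V09}. Its applications to bundles and to subvarieties are modeled on \cite{V96} and \cite{SV}, where hyperk\"ahler and hypercomplex manifolds are considered. Open orbits of the Zariski closure of a dividing group were exploited by Y.~Benoist \cite{Benoist} in the real case. Our arguments use that the quotient is a closed manifold and has a twistor space. Thus they cover neither cocompact actions of non-discrete groups nor the octonionic projective plane.

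\section{Weyl structures on bounded domains}\label{2}

We first describe the bundle of Weyl structures of a locally flat quaternionic manifold in elementary terms. Then we construct the section on which the rest of the article is based.

\subsection{Locally flat quaternionic structures}\label{2.1}
Throughout, $n\geq2$ and $N=n+1$. We view $V=\H^N$ as a right vector space over $\H$, and hence as a complex vector space of dimension $2N$ with the antilinear map $Jv=v\mathbf j$. We write $V^*$ for the complex dual and $V^\vee$ for the left vector space of $\H$-linear maps $V\to\H$. The group $G=SL(N,\H)$ consists of the elements of $SL(V)=SL(2N,\C)$ which commute with $J$. The complex projective space $\PP(V)$ fibers over $\HP^n$, and the fibers are projective lines, called \emph{twistor lines}.

A \emph{locally flat quaternionic manifold} is a connected manifold $M$ with an atlas modeled on $\HP^n$ and $G/\{\pm1\}$. We denote its developing map by $\dev:\tilde M\to\HP^n$. A subset of $\HP^n$ is \emph{bounded} if its closure misses some quaternionic hyperplane. A \emph{ball} is the set of positive lines of a quaternionic Hermitian form of signature $(1,n)$. We call $M$ \emph{quaternionic hyperbolic} if $\dev$ is a diffeomorphism onto a ball.

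\subsection{The bundle of Weyl structures}\label{2.2}
For the model $\HP^n$, the bundle $A$ of \cite{CM} is the space of pairs formed by a quaternionic line and a complementary hyperplane. A Weyl structure is thus a smooth choice of a complement to each line. Equivalently, it assigns to a vector $v\neq0$ a functional $\eta_v\in V^\vee$, such that $\eta_v(v)=1$ and $\eta_{va}=a^{-1}\eta_v$ for $a\in\H^*$. We identify the tangent space at $v\H$ with $\ker\eta_v$. By Section 2.6 of \cite{CM}, the Rho tensor is the fiber component of the derivative of the section. Up to a constant factor, this is
\[
\Rho(u,u')=-\Re(\partial_u\eta)(u'),\qquad u,u'\in\ker\eta_v .
\]
The section is Lagrangian if and only if $\Rho$ is symmetric, see Section 3.4 of \cite{CM}. This means that the one-form $\Re\eta$ is closed. Then locally $\Re\eta=d\log\sigma$ for a positive function with $\sigma(va)=|a|\sigma(v)$, and $\Rho$ is the restriction of $-\sigma^{-1}\operatorname{Hess}\sigma$ to $\ker\eta_v$. With this sign, the hyperbolic metric on a ball has positive definite Rho tensor.

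\subsection{The canonical section}\label{2.3}
Let $\Omega\subset\HP^n$ be a bounded domain, let $\cC\subset V\setminus\{0\}$ be its preimage, and let $\operatorname{Aut}(\Omega)$ be its stabilizer in $G$. Following \cite{Z18}, we consider the dual cone
\[
\cC^\vee=\{0\}\cup\{\xi\in V^\vee:\xi\text{ has no zero on }\cC\}.
\]
It is closed since $\Omega$ is open, and it has non-empty interior since $\Omega$ is bounded.

\begin{lemma}\label{harnack}
For each compact set $C\subset\cC$ there is $c>0$ such that $|gv|\geq c\|g\|$ for all $v\in C$ and $g\in\operatorname{Aut}(\Omega)$. In particular, $\operatorname{Aut}(\Omega)$ acts properly on $\Omega$. If $\pi$ is the limit of a sequence $g_\nu/\|g_\nu\|$ with $g_\nu\in\operatorname{Aut}(\Omega)$, then $\pi$ has no zero on $\cC$, it maps $\Omega$ to $\overline\Omega$, and $\xi\circ\pi\in\cC^\vee$ for all $\xi\in\cC^\vee$.
\end{lemma}
\begin{proof}
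By compactness, $|\xi(v)|\geq c'|\xi|$ for $v\in C$ and $\xi\in\cC^\vee$. Applying this to $\xi_i\circ g$, where $\xi_1,\dots,\xi_N\in\cC^\vee$ is a basis of $V^\vee$, gives the estimate. If both $v$ and $gv/|gv|$ lie in $C$, then $|v|\geq c\|g^{-1}\||gv|\geq c^2\|g^{-1}\|\|g\|$, which implies properness. The statements on $\pi$ follow by passing to the limit.
\end{proof}

Integrating over the unit vectors in $\cC^\vee$ with respect to the round measure, we define a smooth function $\sigma>0$ on $\cC$ by
\begin{equation}\label{sigma}
\sigma(v)^{-4N}=\int|\xi(v)|^{-4N}d\xi .
\end{equation}
The right hand side is a constant multiple of the Lebesgue integral of $e^{-|\xi(v)|}$ over $\cC^\vee$, so $\sigma$ is invariant under $\operatorname{Aut}(\Omega)$. It satisfies $\sigma(va)=|a|\sigma(v)$ and hence defines an invariant Lagrangian Weyl structure $\eta$ on $\Omega$. For $u\in V$ we put
\[
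\Delta_u=\textstyle\sum_a\partial_{ua}^2,
\]
where $a$ runs through $1,\mathbf i,\mathbf j,\mathbf k$.

\begin{prop}\label{psh}
The Rho tensor of $\eta$ satisfies $\sum_a\Rho(ua,ua)>0$ for all non-zero $u\in\ker\eta_v$. For arbitrary $u\in V$, $u_0=u-v\eta_v(u)$ and $t\in\R$, we have
\[
\Delta_u(\sigma^{-t})=t\sigma^{-t}\Big(\textstyle\sum_a\Rho(u_0a,u_0a)+(t-2)|\eta_v(u)|^2\Big).
\]
In particular, $\Delta_u(\sigma^{-t})>0$ for $t>2$ and $u\neq0$.
\end{prop}
\begin{proof}
Put $\kappa=4N$ and $f=\sigma^{-\kappa}$. Let $\langle\ \rangle$ denote the mean with respect to the probability measure proportional to $|\xi(v)|^{-\kappa}d\xi$. With $w=\xi(v)^{-1}\xi(u)$, we have $|\xi(v+ua)|=|\xi(v)||1+wa|$. Differentiating \eqref{sigma}, we get
\[
\partial_{ua}f=-\kappa f\Re(\langle w\rangle a),\qquad \Delta_uf=\kappa(\kappa-2)f\langle|w|^2\rangle .
\]
The first equation shows that $\eta_v(u)=\langle w\rangle$. The chain rule now gives
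\[
\Delta_u(\sigma^{-t})=t\sigma^{-t}\big((\kappa-2)\langle|w-\langle w\rangle|^2\rangle+(t-2)|\langle w\rangle|^2\big).
\]
Replacing $u$ by $u_0$ replaces $w$ by $w-\langle w\rangle$. Hence the case $t=-1$ shows that $\sum_a\Rho(u_0a,u_0a)=(\kappa-2)\langle|w-\langle w\rangle|^2\rangle$. This is positive for $u_0\neq0$, since $\cC^\vee$ has interior points.
\end{proof}

\section{Monge--Amp\`ere forms and the twistor space}\label{3}

We now turn the positivity in Proposition \ref{psh} into restrictions on complex analytic objects. The mechanism is always the same: a form which is both exact and non-negative has to vanish.

\subsection{Mixed determinants}\label{3.1}
For $\theta\in V^*$ define $\theta^J\in V^*$ by $\theta^J(v)=\overline{\theta(Jv)}$. Each $\xi\in V^\vee$ can be uniquely written as $\theta-\mathbf j\theta^J$, and we put $[\xi]=\theta\wedge\theta^J$. The product $[\xi_1]\wedge\dots\wedge[\xi_c]$ is non-zero if and only if the $\xi_i$ are independent over $\H$. If the $\xi_i$ are transformed by a quaternionic matrix, it gets multiplied by the complex determinant of that matrix, which is real and non-negative. We fix a basis of $V^\vee$ and denote the corresponding product by $e\in\Lambda^{2N}V^*$.

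Let $\beta\mapsto\hat\beta$ be the homomorphism from the algebra of all complex valued forms on $V$ to $\Lambda V^*$, which sends $\theta$ to $\theta$ and $\bar\theta$ to $\theta^J$. Denoting by $dv$ the Euclidean volume form, there is a unique constant form $\Phi$ of type $(N,N)$ such that
\[
\Phi\wedge\beta=i^{-N}(\hat\beta/e)\,dv\qquad\text{for all $\beta$ of type $(N,N)$}.
\]
By construction, $\Phi$ is $G$-invariant.

We identify a real $(1,1)$-form $\alpha$ with a Hermitian form $u\mapsto\alpha[u]$, in such a way that $i\theta\wedge\bar\theta$ corresponds to $|\theta|^2$. The \emph{quaternionic Hermitian part} of $\alpha$ is given by $\alpha^+[u]=\frac12(\alpha[u]+\alpha[Ju])$. For a real function $f$, we obtain $(i\ddb f)^+[u]=\frac18\Delta_uf$.

\begin{lemma}\label{linalg}
Let $g$ and $\alpha$ be real $(1,1)$-forms, and suppose that $g^+$ is positive definite.

(1) For $\theta_1,\dots,\theta_c\in V^*$ with $c\leq N$, the form $\Phi\wedge g^{N-c}\wedge\prod_ji\theta_j\wedge\bar\theta_j$ is a non-negative multiple of $dv$. It is non-zero if and only if $\theta_1,\theta_1^J,\dots,\theta_c,\theta_c^J$ are linearly independent.

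(2) If $\tr_{g^+}\alpha=0$, then $\Phi\wedge g^{N-2}\wedge\alpha^2$ is a non-positive multiple of $dv$. It vanishes if and only if $\alpha^+=0$.
\end{lemma}
\begin{proof}
Since $(\theta^J)^J=-\theta$, the forms $i\theta\wedge\bar\theta$ and $i\theta^J\wedge\overline{\theta^J}$ both are mapped to $i\theta\wedge\theta^J$. By linearity, $\hat\alpha=\widehat{\alpha^+}$. The spectral theorem over $\H$ provides a basis $\xi_1,\dots,\xi_N$ of $V^\vee$ and $\lambda_j\in\R$, such that $g^+=\frac12\sum|\xi_j|^2$ and $\alpha^+=\frac12\sum\lambda_j|\xi_j|^2$. Then $\hat g=i\sum[\xi_j]$ and $\hat\alpha=i\sum\lambda_j[\xi_j]$.

Expanding the product in (1), we obtain a sum of non-negative terms. One of them is positive precisely if the given functionals can be completed to a quaternionic basis by some of the $\xi_j$, and this proves (1). In (2), the assumption reads as $\sum\lambda_j=0$. The product is a positive multiple of $\sum_{j\neq l}\lambda_j\lambda_l\,dv=-\sum\lambda_j^2\,dv$.
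\end{proof}

\subsection{The exact forms}\label{3.2}
From here to the end of Section \ref{4}, $M$ is a closed locally flat quaternionic manifold such that $\Omega=\dev(\tilde M)$ is bounded. Put
\[
\tilde\cC=\{(x,v)\in\tilde M\times\cC: v\H=\dev(x)\}.
\]
The projection to $\cC$ is a surjective local diffeomorphism, so $\tilde\cC$ is a connected complex manifold. Let $\Pi$ be the group of pairs consisting of a deck transformation and a lift of its holonomy to $G$. The image $\Gamma\subset G$ of $\Pi$ acts cocompactly on $\Omega$. Replacing $\Pi$ by a subgroup of finite index, and $M$ by the corresponding finite cover, does not change $\Omega$. Thus we can arrange that the Zariski closure $H$ of $\Gamma$ in $SL(V)$ is connected. We will assume this in Section \ref{4}.

We obtain two compact complex manifolds
\[
X=\tilde\cC/(\Pi\times2^{\mathbb Z}),\qquad Z=\tilde\cC/(\Pi\times\C^*)
\]
and a holomorphic submersion $X\to Z$. Here $Z$ is the twistor space of $M$, and the fibers of $Z\to M$ are its twistor lines. We call a form or a subset on $\cC$ \emph{invariant} if it is preserved by $\Gamma$ and by real dilations. Invariant objects induce objects on $X$, which we denote by the same symbols.

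\begin{definition}
For $1\leq p\leq N-1$, put $\varphi_p=\sigma^{-2N/p}$. The $p$th \emph{Monge--Amp\`ere form} of $\Omega$ is $\Psi_p=\Phi\wedge(i\ddb\varphi_p)^p$.
\end{definition}

The exponent is chosen such that two things happen at the same time. On the one hand, $2N/p>2$, so $(i\ddb\varphi_p)^+$ is positive definite by Proposition \ref{psh}. On the other hand, $\Phi$ is homogeneous of degree $2N$, so the form in parentheses in
\begin{equation}\label{exact}
\Psi_p=d\big(\Phi\wedge i\bar\partial\varphi_p\wedge(i\ddb\varphi_p)^{p-1}\big)
\end{equation}
is invariant. Hence $\Psi_p$ is exact on $X$.

\subsection{Invariant subvarieties}\label{3.3}
By a \emph{cone} we will now mean a Zariski closed subset of $V$ which is stable under complex scalars. If $Y$ is a cone, then so is $JY$.

\begin{prop}\label{subvar}
(1) Let $Y$ be an irreducible $\Gamma$-invariant cone which meets $\cC$, and suppose that $N<\dim Y<2N$. Then $Y+JY$ is not Zariski dense in $V$.

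(2) There is no irreducible $\Gamma$-invariant cone of codimension one.
\end{prop}
\begin{proof}
Put $p=\dim Y-N$. Then $Y$ induces a non-empty compact analytic subset of $X$, over which $\Psi_p$ integrates to zero by \eqref{exact} and Stokes' theorem for analytic sets. Let $y\in Y\cap\cC$ be a smooth point, and let $\theta_1,\dots,\theta_{N-p}$ be a basis for the annihilator of $T_yY$. The annihilator of $JT_yY$ is spanned by the $\theta_j^J$. Hence by Lemma \ref{linalg}(1), the restriction of $\Psi_p$ to $T_yY$ is non-negative, and it is positive if $T_yY+JT_yY=V$. We conclude that
\begin{equation}\label{deficient}
T_yY+JT_yY\neq V\qquad\text{for all smooth points }y\in Y\cap\cC.
\end{equation}

The condition $T_yY+JT_{y'}Y\neq V$ is locally expressed by the vanishing of minors, which are holomorphic in $y$ and antiholomorphic in $y'$. Since they vanish for $y=y'$, they vanish for all nearby pairs. Thus the addition map $Y\times JY\to V$ fails to be a submersion on a non-empty open subset of its irreducible source, and (1) follows.

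A cone of codimension one meets every complex two-plane $v\H$ in a non-zero vector, so it meets $\cC$. Its tangent spaces have odd dimension and hence are not $J$-invariant. This contradicts \eqref{deficient}.
\end{proof}

\subsection{Holomorphic vector bundles}\label{3.4}
We use two standard results. On a compact connected complex manifold of dimension at least two, every Hermitian metric is conformal to a Gauduchon metric \cite{Gauduchon}. A holomorphic vector bundle which is stable with respect to a Gauduchon metric admits a Hermitian--Einstein metric \cite{LY}, see also \cite{LT}.

Let us call a vector bundle on a projective line \emph{balanced} if it is isomorphic to $\mathcal O(k)^{\oplus r}$ for some $k$.

\begin{thm}\label{bundles}
Let $\mathcal E\to Z$ be a holomorphic vector bundle of rank $r$, which has no coherent subsheaf of rank strictly between $0$ and $r$. Then $\mathcal E$ is balanced on every twistor line.
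\end{thm}
\begin{proof}
Since $N\geq3$, we can consider $\varphi=\varphi_{N-2}$ and $g=i\ddb\varphi$. The Hermitian metric $\varphi^{-1}g^+$ on $\cC$ is invariant under $\Gamma$ and $\C^*$, so it induces a quotient metric $\omega$ on $Z$. A $(1,1)$-form on $Z$ is trace-free for $\omega$ if and only if its pullback is trace-free for $g^+$.

By assumption, $\mathcal E$ is stable for every Gauduchon metric. Choose a Hermitian--Einstein metric for a Gauduchon metric in the conformal class of $\omega$, and let $F$ be the component of its curvature in the trace-free endomorphisms of $\mathcal E$. Locally, $iF=\sum_l\alpha_l\tau_l$, where the $\tau_l$ form an orthonormal frame for the trace-free Hermitian endomorphisms. The $\alpha_l$ are real $(1,1)$-forms, and the Einstein condition says that they are trace-free for $\omega$. The form $\tr(iF\wedge iF)=\sum\alpha_l^2$ is closed by Chern--Weil theory. Pulling back to $X$ and using \eqref{exact}, we get
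\[
\int_X\Psi_{N-2}\wedge\textstyle\sum_l\alpha_l^2=0 .
\]
By Lemma \ref{linalg}(2), this forces $\alpha_l^+=0$ for all $l$.

At a point $v\in\cC$, the vector $v$ itself is vertical for the projection to $Z$, so $\alpha_l[v]=0$. Hence also $\alpha_l[Jv]=0$. But $Jv$ projects to a generator of the tangent space of the twistor line. Thus $F$ vanishes on each twistor line, so $\operatorname{End}\mathcal E$ is flat and therefore trivial on it. By Grothendieck's splitting theorem, $\mathcal E$ is balanced there.
\end{proof}

\begin{remark}
This is the step that fails for $n=1$. The form $\Psi_0=\Phi$ is not invariant under dilations, and there is no function available to correct its degree.
\end{remark}

\section{The Zariski closure of the holonomy}\label{4}

The aim of this section is to show that $\Omega$ is semialgebraic and invariant under a connected semisimple group. Recall that $H$ is connected. Hence a cone is $\Gamma$-invariant if and only if each of its irreducible components is $H$-invariant.

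\subsection{Irreducibility}\label{4.1}

\begin{prop}\label{irred}
The group $H$ acts irreducibly on the complex vector space $V$. In particular, $H$ is semisimple.
\end{prop}
\begin{proof}
Suppose first that $W\neq0,V$ is a $\Gamma$-invariant quaternionic subspace. We claim that some non-zero element of $\cC^\vee$ vanishes on $W$.

Choose an affine chart $\{\xi_\infty\neq0\}\cong\H^n$ which contains $\overline\Omega$. There is a real affine function $\lambda$ on this chart, which vanishes on the lines contained in $W$ and is positive somewhere on $\Omega$. For small $\epsilon>0$, let $x_+$ be a maximum point of $\lambda(x)+\epsilon|x|^2$ on $\overline\Omega$. Then $x_+\not\subset W$, and $x_+$ lies on a Euclidean sphere that encloses $\Omega$. The quaternionic hyperplane tangent to that sphere at $x_+$ is the kernel of an element $\xi_+\in\cC^\vee$, and it meets $\overline\Omega$ only in $x_+$.

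By cocompactness, there are $\gamma_\nu\in\Gamma$ and $y_\nu\to y$ in $\Omega$ with $\gamma_\nu y_\nu\to x_+$. We may assume that $\gamma_\nu/\|\gamma_\nu\|$ converges to some $\pi$. By Lemma \ref{harnack}, $\pi(y)=x_+$, so the element $\xi_+\circ\pi$ of $\cC^\vee$ has a zero on $\cC$ and hence is zero. It follows that $\pi(\Omega)=\{x_+\}$, so the image of $\pi$ is the line $x_+$. Since $\pi$ preserves $W$, we get $\pi(W)=0$. Thus $\xi_\infty\circ\pi$ is a non-zero element of $\cC^\vee$ that vanishes on $W$, as claimed.

Let $W'\subset V^\vee$ be the span of all elements of $\cC^\vee$ that vanish on $W$, and let $c$ be its dimension over $\H$, so $1\leq c<N$. For $\xi_j\in W'$, the products $[\xi_1]\wedge\dots\wedge[\xi_c]$ are non-negative multiples of a fixed form $e'$. Hence for $v\in\cC$ we can define
\[
\zeta_v=\max\frac{[\xi_1]\wedge\dots\wedge[\xi_c]}{|\xi_1(v)|^2\cdots|\xi_c(v)|^2}=\psi(v)e',
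\]
where the maximum is taken over non-zero $\xi_j\in W'\cap\cC^\vee$. This is an invariant continuous form of type $(2c,0)$ with $\psi>0$. It is pulled back from the quotient of $V$ by the annihilator of $W'$, which has complex dimension $2c$. Thus $\partial\zeta=0$ in the sense of currents.

Put $p=N-c$ and let $\mu$ be the $(1,0)$-form $\widehat{\bar\partial\varphi_p}$, so that $\partial\mu=\widehat{\ddb\varphi_p}$. Considering types, we get
\[
\zeta\wedge(\partial\mu)^p\wedge\bar e=d\big(\zeta\wedge\mu\wedge(\partial\mu)^{p-1}\wedge\bar e\big),
\]
and the form in parentheses is invariant. By Lemma \ref{linalg}(1), the left hand side is everywhere a positive multiple of $e\wedge\bar e$. Integrating over $X$ gives a contradiction.

Now let $W\neq0,V$ be an invariant complex subspace. Both $W\cap JW$ and $W+JW$ are quaternionic, so $V=W\oplus JW$. The holomorphic vector field $w_1+Jw_2\mapsto w_1$, where $w_1,w_2\in W$, is invariant. It thus descends to the compact manifold $X$ and is complete there. Consequently, $\cC$ is preserved by $(w_1,w_2)\mapsto(tw_1,w_2)$ for $t\in\C^*$. It is also preserved by the maps $\cos t+\sin t\,J$, which act on $(w_1,w_2)$ by real rotations. Together, these maps generate $GL(2,\C)$. Choosing a point of $\cC$ with $w_1,w_2$ independent, we see that $\cC$ contains a dense subset of the quaternionic span of $w_1$ and $w_2$. Hence $\overline\Omega$ contains a quaternionic projective line. Such a line meets every hyperplane, which contradicts boundedness.
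\end{proof}

\subsection{The open orbit}\label{4.2}
We need the following theorem of Fulton and Hansen \cite{FH}. If the secant variety of a smooth irreducible projective variety of dimension $d$ has dimension $2d+1$, then the union of its embedded tangent spaces has dimension $2d$.

\begin{prop}\label{orbit}
The group $H$ has a Zariski open orbit $U\subset\PP(V)$, which contains all twistor lines over $\Omega$.
\end{prop}
\begin{proof}
We have to show that each $z\in\cC$ projects to a point with dense orbit. If not, choose an irreducible invariant cone $Y\neq V$ containing $z$, of maximal dimension. By Proposition \ref{irred}, there is a unique closed $H$-orbit in $\PP(V)$. The cone $Y_1$ over it spans $V$ and is contained in each non-zero invariant cone. In particular, $JY_1=Y_1\subset Y$.

The closure of $Y+Y_1$ is an irreducible invariant cone containing $Y$. It cannot equal $Y$, since then $Y$ would be stable under translations by the span of $Y_1$. Hence $Y+Y_1$ is dense in $V$. This implies that $\dim Y+\dim Y_1\geq2N$ and that $Y+JY$ is dense. Proposition \ref{subvar}(1) now gives $\dim Y\leq N$, so $Y=Y_1$ has dimension $N$.

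Thus $\PP(Y_1)$ is smooth of dimension $N-1$, and its secant variety is all of $\PP(V)$, which has dimension $2N-1$. By the theorem of Fulton and Hansen, the tangent spaces of $\PP(Y_1)$ sweep out a hypersurface. This hypersurface is $H$-invariant, contradicting Proposition \ref{subvar}(2).
\end{proof}

\subsection{Jumping lines}\label{4.3}
Choose a composition series for the isotropy representation of $U$. This defines an $H$-invariant filtration of the tangent bundle of $U$ by algebraic subbundles. Its graded pieces $\mathcal E_1,\dots,\mathcal E_s$ are homogeneous bundles induced by irreducible representations, and we denote their ranks by $r_i$. By Proposition \ref{orbit}, each $\mathcal E_i$ induces a holomorphic vector bundle on $Z$.

We will use two classical facts. A meromorphic function on a connected neighborhood of a line in a complex projective space is rational \cite{Barth}. A vector bundle on a complex projective space, which is trivial on all lines through one point, is trivial, see Theorem I.3.2.1 of \cite{OSS}.

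\begin{lemma}\label{balanced}
Each $\mathcal E_i$ is balanced on all twistor lines over $\Omega$.
\end{lemma}
\begin{proof}
A coherent subsheaf of rank $r$ of the induced bundle on $Z$ defines a meromorphic section of the Grassmann bundle of $r$-planes. We lift this section to $\tilde\cC/\C^*$. Near a twistor line, the map $\tilde\cC/\C^*\to U$ is an open embedding. There the ratios of the Pl\"ucker coordinates of the section, taken in a rational frame of $\mathcal E_i$, are rational functions. By the identity theorem, the lifted section is everywhere the pullback of a rational section over $U$. This rational section is invariant under $\Gamma$ and hence under $H$. Since $U$ is homogeneous, it is regular and corresponds to a subrepresentation of the isotropy group. Hence $r=0$ or $r=r_i$, and Theorem \ref{bundles} applies.
\end{proof}

\begin{thm}\label{semialg}
The domain $\Omega$ is semialgebraic. It is preserved by a connected semisimple subgroup $S\subset G$, which acts irreducibly on $V$ and cocompactly on $\Omega$.
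\end{thm}
\begin{proof}
Let $\mathcal J$ be the set of those lines in $\PP(V)$ which are not contained in $U$, or on which some $\mathcal E_i$ is not balanced. By semicontinuity, this is a Zariski closed subset of the Grassmannian of lines. It is $H$-invariant and, by Lemma \ref{balanced}, it contains no twistor line over $\Omega$. We claim that $\mathcal J$ has a component of codimension one.

If not, then a general pencil of lines avoids $\mathcal J$, by Kleiman's transversality theorem. The pencil consists of all lines through a point in some plane, so this plane is contained in $U$. On all lines of the pencil, $\mathcal E_i$ is isomorphic to $\mathcal O(k_i)^{\oplus r_i}$ for a fixed integer $k_i$. Hence the same is true on the whole plane. Let $h$ be the hyperplane class. The tangent bundle of $\PP(V)$ has Chern character $2Ne^h-1$, so on the plane we get $\sum r_ie^{k_ih}=2Ne^h-1$. This means that
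\[
\textstyle\sum r_i=2N-1,\qquad\sum r_ik_i=2N,\qquad\sum r_ik_i^2=2N .
\]
The last two equations give $\sum r_ik_i(k_i-1)=0$, so each $k_i$ equals $0$ or $1$. Then the first two equations contradict each other, and the claim follows.

A component of $\mathcal J$ of codimension one is the zero set of a homogeneous polynomial $Q$ of degree $d>0$ in the Pl\"ucker coordinates. As a function on decomposable bivectors, $Q$ is unique up to scale if $d$ is minimal. It is therefore $H$-invariant, since $H$ has no non-trivial characters. Put $q(v)=Q(v\wedge Jv)$. This is a complex valued polynomial on the real vector space $V$, which satisfies $q(va)=|a|^{2d}q(v)$. It is invariant under $H\cap G$ and has no zero on $\cC$.

Let $x\in\partial\Omega$. There are $\gamma_\nu\in\Gamma$ and vectors $v_\nu$ in a compact subset of $\cC$, such that $\gamma_\nu v_\nu\H\to x$. The sequence $\gamma_\nu$ leaves every compact subset of $G$, since otherwise $x$ would lie in $\Omega$. By Lemma \ref{harnack}, $|\gamma_\nu v_\nu|\to\infty$, and thus
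\[
q(\gamma_\nu v_\nu/|\gamma_\nu v_\nu|)=|\gamma_\nu v_\nu|^{-2d}q(v_\nu)\to0 .
\]
So $q$ vanishes on $\partial\Omega$, and $\Omega$ is a connected component of $\{q\neq0\}\subset\HP^n$. In particular, it is semialgebraic and invariant under the identity component $S$ of the Lie group $H\cap G$. Since $\Gamma$ commutes with $J$, the group $H\cap G$ is a real form of $H$. Hence $S$ is semisimple, acts irreducibly on $V$, and contains a subgroup of finite index in $\Gamma$.
\end{proof}

\section{Uniformization}\label{5}

\subsection{Domains with a cocompact semisimple group}\label{5.1}
It remains to show that the boundary of a domain as in Theorem \ref{semialg} is smooth. We can then apply Theorem 1.2 of \cite{Z16}: a bounded domain $\Omega\subset\HP^n$ with $C^1$ boundary is a ball, provided that the boundary points at which orbits of $\operatorname{Aut}(\Omega)$ accumulate span $V$.

\begin{prop}\label{ball}
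Let $\Omega\subset\HP^n$ be a bounded semialgebraic domain. Suppose that a connected semisimple subgroup $S\subset\operatorname{Aut}(\Omega)$ acts irreducibly on the complex vector space $V$ and cocompactly on $\Omega$. Then $\Omega$ is a ball.
\end{prop}
\begin{proof}
Fix a Cartan decomposition $S=K\exp(\mathfrak a^+)K$, where $\mathfrak a^+$ is a closed Weyl chamber. Consider the finitely many non-zero elements $E\in\mathfrak a^+$ on which each simple restricted root takes the value $0$ or $1$. Such an element decomposes $V$ into quaternionic eigenspaces $V_0\oplus\dots\oplus V_m$, with $m\geq1$ and eigenvalues decreasing in steps of one. The Lie algebra of $S$ decomposes as $\bigoplus\mathfrak s_j$, with $\mathfrak s_jV_i\subset V_{i+j}$. The centralizer $L$ of $E$ in $S$ acts irreducibly on $V_0$.

The projections $\pi_0$ and $\pi_m$ onto $V_0$ and $V_m$ are limits of multiples of $\exp(tE)$ for $t\to\pm\infty$, so Lemma \ref{harnack} applies to them. Hence $F=\pi_0(\Omega)$ is an open subset of the quaternionic projective space of $V_0$, and $F\subset\overline\Omega$. Moreover, the functionals $\xi\circ\pi_m$ with $\xi\in\cC^\vee$ lie in $\cC^\vee$ and fill a set with interior points in $V_m^\vee$. They vanish on $V_0$, so $F\subset\partial\Omega$.

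The sets $S\cdot F$ obtained in this way cover $\partial\Omega$. Indeed, write a boundary point as $\lim k_\nu a_\nu y_\nu$, with $k_\nu\in K$, $a_\nu\in\exp(\mathfrak a^+)$ and $y_\nu$ convergent in $\Omega$. Passing to a subsequence, $k_\nu$ converges, and each simple root either converges or tends to infinity on $\log a_\nu$. Let $E$ take the value $1$ exactly on the roots of the second kind. Then $a_\nu/\|a_\nu\|$ converges to a multiple of $a\pi_0$ for some $a\in\exp(\mathfrak a)$, so the point lies in $S\cdot F$.

The semialgebraic set $\partial\Omega$ separates $\HP^n$, so it has dimension $4n-1$. The points near which it is a smooth hypersurface thus form a non-empty $S$-invariant open subset of $\partial\Omega$. By Sard's theorem, we can choose $E$ and such a point $w\H\in F$, for which $S\times F\to\partial\Omega$ is a submersion at $(1,w\H)$. The tangent space of $\partial\Omega$ at $w\H$ then corresponds to the real hyperplane
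\[
T=V_0\oplus\mathfrak s_1w\oplus\dots\oplus\mathfrak s_mw\subset V .
\]
If $\xi\in\cC^\vee$ is non-zero and $\xi(w)=0$, then $\ker\xi\subset T$. Otherwise this hyperplane would contain nearby points on both sides of $\partial\Omega$, and hence would meet $\Omega$. But a real hyperplane contains only one quaternionic hyperplane. It follows that $V_m^\vee$ is spanned over $\H$ by a single element $\xi\in\cC^\vee$, and that $\mathfrak s_mw=T\cap V_m$ has real dimension $3$.

We claim that $\dim_\H V_0=1$. Put $\mathfrak z=\{\xi\circ B:B\in\mathfrak s_m\}$, which is a real subspace of $V_0^\vee$. For $B\in\mathfrak s_m$ we have $B^2=0$, so $\xi+t\,\xi\circ B=\xi\circ\exp(tB)$ lies in $\cC^\vee$ for all $t$. Letting $t\to\infty$, we get $\mathfrak z\subset\cC^\vee$. Hence no non-zero element of $\mathfrak z$ has a zero on $F$, and evaluation at $w$ shows that $\dim_\R\mathfrak z=3$. For $l\in L$, we have $\xi\circ l=b\xi$ for some $b\in\H^*$, and therefore $\mathfrak z\circ l=b\mathfrak z$. By irreducibility of $V_0$, the space $\mathfrak z$ spans $V_0^\vee$ over $\H$.

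Suppose that $\dim_\H V_0\geq2$. Let $F'\supset F$ be the set of quaternionic lines in $V_0$ on which no non-zero element of $\mathfrak z$ vanishes. Its complement is the union of a two-parameter family of quaternionic hyperplanes and hence has real codimension at least two. So $F'$ is connected and dense. Since $\overline\Omega$ contains no projective line, $F$ is not dense. Thus there is a point $x\in F'\cap(\overline F\setminus F)$.

The parabolic subgroup $L\exp(\bigoplus_{j>0}\mathfrak s_j)$ is cocompact in $S$, so it acts cocompactly on $\Omega$. The map $\pi_0$ commutes with $L$ and is invariant under the second factor. Hence $L$ acts cocompactly on $F$. We can therefore find positive multiples $\lambda_\nu$ of elements of $L$, acting on $V_0$, and vectors $v_\nu\to v'$ with $v'\H\in F$, such that $\lambda_\nu v_\nu\to v$ with $v\H=x$. For $\zeta\in\mathfrak z$ we have
\[
\zeta\circ\lambda_\nu=b_\nu T_\nu(\zeta),\qquad\text{where }|b_\nu|=1\text{ and }T_\nu\in GL(\mathfrak z).
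\]
In particular, $|T_\nu(\zeta)(v_\nu)|=|\zeta(\lambda_\nu v_\nu)|$. Evaluation at $v'$ and at $v$ is injective on $\mathfrak z$, so $T_\nu$ and $T_\nu^{-1}$ are bounded. Since $\mathfrak z$ spans $V_0^\vee$, the maps $\lambda_\nu^{-1}$ are bounded as well. But then $\lambda_\nu^{-1}v\to v'$, so $\lambda_\nu^{-1}x\in F$ for large $\nu$. This gives $x\in F$, a contradiction, and the claim is proved.

Now $F$ is the single point $w\H$, and its $S$-orbit contains a neighborhood of $w\H$ in $\partial\Omega$. For any $x\in\partial\Omega$, irreducibility provides $g\in S$ with $\pi_0(gx)\neq0$. Then $\exp(tE)gx$ converges to $w\H$, so $x$ lies in that orbit. Hence $\partial\Omega$ is a single orbit, and it is a smooth connected hypersurface. Its complement in the simply connected space $\HP^n$ has two components, one of which is $\Omega$. All boundary points are accumulation points of $S$-orbits in $\Omega$, and they span $V$. So Theorem 1.2 of \cite{Z16} applies.
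\end{proof}

\subsection{The rigidity theorem}\label{5.2}

\begin{thm}\label{main}
Let $n\geq2$.

(1) A closed locally flat quaternionic manifold of dimension $4n$, whose developing map has bounded image, is quaternionic hyperbolic.

(2) A bounded domain in $\HP^n$, on which a discrete group of projective transformations acts cocompactly, is a ball.
\end{thm}
\begin{proof}
(1) By Theorem \ref{semialg} and Proposition \ref{ball}, the image $\Omega$ of $\dev$ is a ball. Its hyperbolic metric is preserved by the holonomy and hence induces a metric on $M$, which is complete by compactness. So $\dev$ is a covering of $\Omega$ and thus a diffeomorphism.

(2) By Lemma \ref{harnack}, the group acts properly on the domain, and since it acts cocompactly, it is finitely generated. By Selberg's lemma, it has a torsion-free subgroup of finite index. This subgroup acts freely, and (1) applies to the quotient.
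\end{proof}

\subsection{Positive Rho tensors}\label{5.3}
Boundedness of the developing map is not an intrinsic condition. We conclude by showing that it follows from a condition on a section of $A\to M$.

\begin{cor}\label{rho}
Let $M$ be a closed locally flat quaternionic manifold of dimension $4n\geq8$. Then $M$ admits a Lagrangian Weyl structure with positive definite Rho tensor if and only if it is quaternionic hyperbolic.
\end{cor}
\begin{proof}
On a ball defined by a Hermitian form $h$, the function $\sigma=h^{1/2}$ defines an invariant Weyl structure of this type.

Conversely, let $\eta$ be such a Weyl structure, and use $\Rho$ as a complete metric on $\tilde M$. On the $\H^*$-bundle over $\tilde M$ pulled back from $V\setminus\{0\}$, we can write $\Re\eta=d\log\sigma$. Fix $y\in\tilde M$, let $\xi\in V^\vee$ define the hyperplane that $\eta$ assigns to $y$, and consider $f=\log(|\xi|/\sigma)$ on the open subset $\{\xi\neq0\}$ of $\tilde M$. We will show that this subset is all of $\tilde M$.

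The differential $df_x$ vanishes if and only if $\ker\xi$ is the hyperplane assigned to $x$, and then the Hessian of $f$ at $x$ equals $\Rho$. The germ of $df$ at $x$ depends only on the point of $A$ determined by $(x,\xi)$. The map that sends this point to $df_x$ is a bundle isomorphism $A\to T^*M$, which takes $\eta$ to the zero section. By compactness of $M$, there are constants $r,c,\delta>0$ with $2\delta/c<r$ and the following property. Whenever $|df_x|\leq\delta$, the ball $B(x,r)$ is geodesically convex, and $f$ is defined and has Hessian at least $c$ on it. In this situation, the downward gradient line from $x$ stays within distance $2\delta/c$ of $x$, and it converges to the unique critical point in $B(x,r)$.

Let $\mathcal B$ be the set of points whose downward gradient line converges to $y$. It is open and contains $y$. Suppose that $x_\nu\in\mathcal B$ converges to $x\in\tilde M$. Since $f(x_\nu)\geq f(y)$, we have $\xi(x)\neq0$, and so $f(x_\nu)-f(y)\leq C$ for some $C$. The gradient line from $x_\nu$ enters $\{|df|\leq\delta\}$ after time at most $C/\delta^2$ and length at most $C/\delta$. It does so within distance $2\delta/c$ of $y$. Up to this moment, all these lines stay in a fixed compact subset of $\{\xi\neq0\}$. Passing to the limit, the gradient line from $x$ reaches a point with $|df|\leq\delta$ within distance $2\delta/c$ of $y$. Hence $x\in\mathcal B$, and by connectedness $\mathcal B=\tilde M$.

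Thus each of the hyperplanes chosen by $\eta$ misses $\dev(\tilde M)$. Since $\Rho$ is non-degenerate, these hyperplanes form an open set, so they also miss the closure of $\dev(\tilde M)$. Now Theorem \ref{main} applies.
\end{proof}

\begin{remark}
Positivity of the quaternionic Hermitian part of $\Rho$, which is all that is needed in Section \ref{3}, is not sufficient in Corollary \ref{rho}. Identify $\H^4$ with the space of real $4\times4$ matrices and take $\cC=\{\det>0\}$. A torsion-free cocompact lattice in $SL(4,\R)$ acts freely, properly and cocompactly on $\cC/\H^*\subset\HP^3$. Up to a constant, $\det(v)^{-1}$ is the integral of $|\xi(v)|^{-4}$ over the real unit covectors $\xi$. Hence the proof of Proposition \ref{psh}, with $\kappa=4$, shows that $\sigma=\det^{1/4}$ defines a Lagrangian Weyl structure whose Rho tensor has positive definite Hermitian part. However, $\cC/\H^*$ is homotopy equivalent to $\mathbb{RP}^3$, so the quotient is not aspherical.
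\end{remark}

\end{document}
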